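\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\poly}{poly}

\title{Pseudorandom bits for programs over any finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct two explicit pseudorandom generators for read-once products $\prod_{i=1}^n g_i^{x_i}$ over a fixed finite group $G$. Both work when the bits are read in any order.
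\begin{enumerate}
\item For \emph{every} finite group, and hence for permutation branching programs of any constant width, we achieve error $\eps$ with seed length
\[
c_G\log(n/\eps)\Bigl(1+\frac{\log(1/\eps)}{\log\log(n/\eps)}\Bigr).
\]
This is the optimal $O(\log n)$ for error $1/\poly\log n$, and it is $O(\log^2 n/\log\log n)$ for error $1/\poly(n)$. The best previous bounds were $O(\log n\log\log n)$ and $O(\log^2 n)$, even in a fixed order. The proof shows that a little noise turns a group program into a mixture of small circuits, and then fools all small circuits using one advice string that is shared by many rounds of restrictions.

\item For every \emph{nilpotent} group we achieve the optimal seed length $c_G\log(n/\eps)$ for all $\eps$. This contains the theorem of Lee and Viola for $p$-groups and the theorem of Krak for cyclic groups.
\end{enumerate}
Optimal seed length for non-nilpotent groups and polynomially small error remains open.
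\end{abstract}

\section{Introduction}

How many random bits are needed to simulate a random walk on a fixed finite group, when the steps of the walk are not known in advance? This is one of the simplest questions in pseudorandomness for small space whose answer is not known. We begin with the definitions. Logarithms are in base $2$, and $U$ is the uniform distribution on a set that will be clear from context. We assume $n\ge2$ and $0<\eps\le1/2$. Each occurrence of $c_x$ stands for a constant depending only on $x$.

\begin{definition}[Generators]
A distribution $X$ on $\Sigma^n$ \emph{$\eps$-fools} a function $f$ on $\Sigma^n$ if $f(X)$ and $f(U)$ have statistical distance at most $\eps$. An \emph{explicit pseudorandom generator (PRG)} with seed length $s$ samples such an $X$ from $s$ uniform bits in time $\poly(n,\log(1/\eps))$.
\end{definition}

\begin{definition}[Programs and products]
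A \emph{program} over a group $G$ is a function $x\mapsto g_1^{x_1}\cdots g_n^{x_n}$ on $\zo^n$, where $g_i\in G$. A \emph{$w$-block product} over $G$ with alphabet $\Sigma$ is a function
\[
f(x)=f_1(x_{I_1})\cdots f_\ell(x_{I_\ell})
\]
on $\Sigma^n$, where the $I_j\subseteq[n]$ are disjoint sets of size at most $w$, and the $f_j\colon\Sigma^{I_j}\to G$ are arbitrary. When $w=1$ and $\Sigma=\zo$ we just say \emph{product}.
\end{definition}

A generator for products fools programs in any order. A permutation read-once branching program (ROBP) of width $k$, reading its bits in any order, is a function of a product over the symmetric group $\mathbb{S}_k$.

\paragraph{PRGs for arbitrary groups.}
The generators of Nisan \cite{Nis92} and of Impagliazzo, Nisan, and Wigderson (INW) \cite{INW94} have seed length $O(\log^2 n)$ for error $1/n$, in a fixed order. Kouck\'y, Nimbhorkar, and Pudl\'ak \cite{KNP11} showed that for programs the INW generator needs only $c_G\log n\log(1/\eps)$ bits. De \cite{De11}, Steinke \cite{Ste12}, and recently Cohen, Doron, and Goldgraber \cite{CDG26} improved the dependence on the width $k$, which now stands at $O((\log k+\log(1/\eps))\log n)$. The dependence on $n$ and $\eps$ has stayed the same, and no spectral analysis of INW can improve it \cite{HPV24}. In any order, the best bound is $c_G\log(n/\eps)(\log(1/\eps)+\log\log n)$, by polarizing random walks \cite{CHHL19} together with Fourier estimates \cite{RSV13,LPV22}.

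For $\eps=1/n$ all of these bounds are at least $\log^2 n$, even for $\mathbb{S}_3$. Shorter seeds are known for \emph{weighted} generators \cite{PV21}, which are not probability distributions. The recently announced proof of $\mathrm{L}=\mathrm{BPL}$ \cite{OAI26} does not go through a PRG either; see the discussion in \cite{CDG26}.

\paragraph{PRGs for special groups.}
Seed length $c_G\log(n/\eps)$, which is optimal, was obtained for $\Z_2$ by Naor and Naor \cite{NN93}, and for cyclic groups of prime-power order in \cite{LRTV09,MZ09}. For other cyclic groups, the nearly optimal bound of \cite{GKM18} was recently made optimal by Krak \cite{Kra26}. Lee and Viola \cite{LV25} gave the first optimal generator for non-commutative groups. It works for every $p$-group, in any order. They also gave seed length $c_G\log(n/\eps)\log(1/\eps)$, in any order, for Dedekind groups. They asked for an improvement over any non-commutative group whose order is not a prime power, and named as candidates $\mathbb{S}_3$, Dedekind groups, and the direct product of a $p$-group and a $q$-group.

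\subsection{Our results}

Our first theorem gives an improvement over all finite groups at once.

\begin{theorem}\label{thm:all}
Let $G$ be a finite group. There is an explicit PRG that $\eps$-fools products of length $n$ over $G$ with seed length
\[
c_G\log(n/\eps)\Bigl(1+\frac{\log(1/\eps)}{\log\log(n/\eps)}\Bigr).
\]
\end{theorem}

For every $\eps$ this saves a factor of order $\log\log(n/\eps)$ over the previous bound for any order. It also beats the fixed-order bounds whenever $1/\poly(n)\le\eps\le o(1)$. We single out two settings.

\begin{corollary}
Permutation ROBPs of constant width can be fooled in any order with seed length $O(\log n)$ for error $1/\poly\log n$, and with seed length $O(\log^2 n/\log\log n)$ for error $1/\poly(n)$.
\end{corollary}

To our knowledge this is the first generator for this model with seed length $o(\log^2 n)$ and error $1/n$. In any order, seed length $O(\log n)$ was not known for general groups even for constant error.

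Our second theorem enlarges the class of groups for which the seed length is optimal for all $\eps$. Recall that a finite group is \emph{nilpotent} if it is a direct product of $p$-groups, for possibly different primes $p$.

\begin{theorem}\label{thm:nil}
Let $G$ be a finite nilpotent group. There is an explicit PRG that $\eps$-fools products of length $n$ over $G$ with seed length $c_G\log(n/\eps)$. The same holds for $w$-block products on $n$ bits, with seed length $c_{G,w}\log(n/\eps)$.
\end{theorem}

This contains the main theorem of \cite{LV25}. It also gives optimal generators for two of their three candidates, since Dedekind groups are nilpotent.

\paragraph{Techniques, and what they owe to earlier work.}
Theorem~\ref{thm:all} uses iterated pseudorandom restrictions \cite{AW89,GMRTV12,RSV13,FK18}. In this method a round typically assigns a constant fraction of the remaining bits, so about $\log n$ rounds are needed. Our rounds leave only a $1/\log^{\Omega(1)}(n/\eps)$ fraction unassigned. Such a round needs much more independence, and the point is to pay for it only once.

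We prove that averaging over the unassigned bits turns a product into a mixture of circuits of size $o(\log(1/\eps)\log(n/\eps))+o(\log(n/\eps))$. This is small enough that we can afford to choose \emph{at random} a short-seed generator that is good for all such circuits. The random choice is then reused in every round. The proof of the mixture statement cuts a program according to the subgroups generated by its intervals, an idea found in \cite{KNP11}, and combines this with Doeblin's splitting of a distribution into a uniform part and a remainder. Reusing one long seed through an extractor goes back to Nisan and Zuckerman \cite{NZ96}, and we use the extractor as a sampler, following \cite{Zuc97}. Cheng and Wu \cite{CW26} recently fixed sampler seeds in a related way, for algorithms that are given the program as input.

The proof of Theorem~\ref{thm:nil} alternates two steps: add a prime to the order of the group, and change the alphabet. This is the plan of Krak's proof for cyclic groups \cite{Kra26}, and our contribution is to carry out both steps for non-commutative groups. For the first step we use Viola's derivative argument \cite{Vio09} and the description of $p$-group products by polynomials \cite{LV25}. For the second we use small bias plus derandomized noise, as in \cite{LV25}.

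\subsection{Future directions and open problems}

We do not obtain optimal seed length for all groups and all errors. The smallest open case is $\mathbb{S}_3$ with $\eps=1/n$. The saving in Theorem~\ref{thm:all} stops at $\log\log(n/\eps)$ because the shared advice must be longer than the circuits it handles. A polynomial saving for width $6$ would give new hitting sets for general ROBPs of width $4$ \cite{DH25}; our saving is too small for that implication.

Our constants $c_G$ are large, and we do not compete with \cite{CDG26} when the width grows. Can one keep their dependence on the width together with our dependence on $\eps$? Can Theorem~\ref{thm:all} be extended to regular ROBPs? We use that products are closed under fixing bits, which is false for regular programs.

\section{Proof of Theorem~\ref{thm:all}}

For $z,u\in\zo^n$ and $T\subseteq[n]$, let $z\star_T u$ be the string that agrees with $u$ on $T$ and with $z$ elsewhere. A \emph{circuit} has one output, and each gate computes an arbitrary function of two bits. Its \emph{size} is the number of gates plus the number of input variables that it reads.

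The theorem follows from two lemmas. The first says that rerandomizing a sparse pseudorandom set of positions makes a product simple. The size of the resulting circuits does not depend on $n$, and it is only linear in the parameter $t$ that controls the error.

\begin{lemma}[Noise leaves a small circuit]\label{lem:noise}
For every finite group $G$ there is an integer $a\ge2$ such that the following holds. Let $R\ge a$ be a power of two and let $t\ge1$ be an integer. There is a random set $T\subseteq[n]$, sampled in time $\poly(n,t,R)$ from $c_G(t\log R+\log\log n)$ bits, with these properties.
\begin{enumerate}
\item $\Pr[i\in T]\le R^{-1/2}$ for every $i$.
\item For every product $f$ over $G$ and every $A\subseteq G$ there is a random function $C\colon\zo^n\to\zo$ such that
\[
\E_C[C(z)]=\Pr_{T,U}[f(z\star_T U)\in A]\qquad\text{for all }z\in\zo^n,
\]
and, except with probability $aR^{-t}$, the function $C$ has a circuit of size at most $tR^a$.
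\end{enumerate}
\end{lemma}

The second lemma gives a generator for small circuits whose seed has two parts: long advice $S$ and a short string $y$. Most advice strings work for all circuits simultaneously.

\begin{lemma}[Fooling small circuits with advice]\label{lem:advice}
Let $R\ge2$ be a power of two, let $M\ge t\ge1$ be integers, and let $B$ be the least power of two with $B\ge6RM^2/t$. There is a map $\Gamma(S,y)\in\zo^n$, computable in time $\poly(n,B)$, with
\[
|S|\le c(B+M\log B)\qquad\text{and}\qquad|y|\le c(t\log B+\log\log n),
\]
such that all but an $R^{-t}$ fraction of the strings $S$ are \emph{good}, meaning that $\Gamma(S,U)$ fools every circuit of size at most $M$ with error $3R^{-t}$.
\end{lemma}

We prove Lemma~\ref{lem:noise} in Section~\ref{sec:noise} and Lemma~\ref{lem:advice} in Section~\ref{sec:advice}. First we put them together.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
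Let $L:=\log(n/\eps)$, let $a$ be as in Lemma~\ref{lem:noise}, and let $R$ be the largest power of two that is at most $L^{1/(4a+4)}$. If $R<a$ then $n\le2^L\le c_G$, and we output uniform bits. So assume $R\ge a$. Then $\log R\le\log L\le c_G\log R$. Set
\[
m:=\Bigl\lceil\frac{2\log(2n/\eps)}{\log R}\Bigr\rceil ,
\]
let $t$ be the least positive integer with $(a+4)mR^{-t}\le\eps/2$, and let $M:=tR^a$.

\paragraph{The generator.}
Choose $S$ once. For $j=1,\dots,m$, independently choose $T_j$ as in Lemma~\ref{lem:noise} and a uniform $y_j$, and put $Z_j:=\Gamma(S,y_j)$. The output is
\[
X:=Z_1\star_{T_1}\bigl(Z_2\star_{T_2}(\cdots(Z_m\star_{T_m}0^n)\cdots)\bigr).
\]

\paragraph{The error.}
Fix a good $S$. Let $f$ be any product, let $A\subseteq G$, and let $C$ be given by Lemma~\ref{lem:noise}. If $z$ is uniform then so is $z\star_TU$. Hence
\begin{align}
\bigl|\Pr[f(Z_j\star_{T_j}U)\in A]-\Pr[f(U)\in A]\bigr|
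&\le\E_C\Bigl|\E[C(Z_j)]-\E[C(U)]\Bigr|\notag\\
&\le(a+3)R^{-t}.\label{eq:round}
\end{align}
Let $X_0:=U$ and $X_j:=Z_1\star_{T_1}(\cdots(Z_j\star_{T_j}U)\cdots)$. For any fixing of the first $j-1$ rounds, the map
\[
u\mapsto f\bigl(Z_1\star_{T_1}(\cdots(Z_{j-1}\star_{T_{j-1}}u)\cdots)\bigr)
\]
is again a product. This product depends on $S$, but that is harmless because \eqref{eq:round} holds for every product. So $f(X_{j-1})$ and $f(X_j)$ are $(a+3)R^{-t}$-close.

The strings $X_m$ and $X$ can differ only if some position lies in every $T_j$. This has probability at most $nR^{-m/2}\le\eps/2$. Adding the probability that $S$ is not good, the total error is at most
\[
m(a+3)R^{-t}+\eps/2+R^{-t}\le\eps .
\]

\paragraph{The seed length.}
Let $k:=\log(1/\eps)+\log L$. We have $m\le c_GL/\log L$ and $t\log R\le c_Gk$, and in particular $t\le c_GL$. Also $B\le12tR^{2a+1}$, so $\log B\le c_G\log R$. Therefore each pair $(T_j,y_j)$ costs at most $c_Gk$ bits, and
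\[
|S|\le c_G\,tR^{2a+1}\le c_G\,k\sqrt L .
\]
The total is at most $c_Gk(\sqrt L+L/\log L)\le c_GkL/\log L$, which is the claimed bound. The running time is $\poly(n,L)$.
\end{proof}

\section{Small bias and extractors}

This section collects the standard tools that we use.

\paragraph{Small bias.}
A distribution $X$ on a finite commutative group is \emph{$\beta$-biased} if $|\E\chi(X)|\le\beta$ for every nontrivial character $\chi$. A distribution on $\zo^N$ is \emph{$(k,\beta)$-biased} if this holds for all nonempty parities of at most $k$ bits.

\begin{fact}[\cite{NN93,AGHP92}]\label{fact:bias}
There are explicit $(k,\beta)$-biased distributions on $\zo^N$ with seed length $O(\log k+\log(1/\beta)+\log\log N)$. For every prime $p$ there are explicit $\beta$-biased distributions on $\F_p^N$ with seed length $c_p\log(N/\beta)$.
\end{fact}

For the second statement one uses the powering construction of \cite{AGHP92} over an extension of $\F_p$. Its two field elements can be sampled from bits to within statistical distance $\beta/4$ at an extra cost of $O(\log(1/\beta))$ bits.

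For $\phi\colon\zo^N\to\mathbb R$ let $L_1(\phi)$ be the sum of the absolute values of its Fourier coefficients. We have $L_1(\phi\phi')\le L_1(\phi)L_1(\phi')$, and the indicator of a linear subspace has $L_1=1$. If $\phi$ has degree at most $k$ and $X$ is $(k,\beta)$-biased, then
\begin{equation}\label{eq:L1}
|\E\phi(X)-\E\phi(U)|\le\beta L_1(\phi).
\end{equation}
By Parseval's identity and Cauchy--Schwarz, any $k$ bits of such an $X$ are $2^{k/2}\beta$-close to uniform.

\paragraph{Extractors.}
A map $\Ext$ is a \emph{$(k,\delta)$-extractor} if $\Ext(S,U)$ is $\delta$-close to uniform whenever $S$ has min-entropy at least $k$.

\begin{fact}[\cite{GUV09}]\label{fact:ext}
For all positive integers $N\ge2B$ and all $\delta>0$ there is a $(2B,\delta)$-extractor $\Ext\colon\zo^N\times\zo^d\to\zo^B$ with $d=O(\log(N/\delta))$, computable in time $\poly(N,\log(1/\delta))$.
\end{fact}

\section{Noise leaves a small circuit: Proof of Lemma~\ref{lem:noise}}\label{sec:noise}

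We start with an example that shows the idea.

\begin{example}
Over $\Z_2$ a program is a parity. If it involves many bits, the noise almost surely hits one of them, and then the output is uniform and independent of $z$. If it involves few bits, it is a small circuit already. Next take a program over $\mathbb{S}_3$ in which every $g_i$ is a transposition, and cut it into runs of equal transpositions. If there are many runs, the noise at their boundaries makes the whole product uniform. If there are few runs, we examine each of them. A run is a parity, so it is either wiped out by the noise or short.
\end{example}

In general we organize the program into a tree of constant depth, and show that the noise wipes out all but a small part of the tree. We may assume $|G|\ge2$. Put
\[
D:=\lceil\log|G|\rceil,\qquad\kappa:=D|G|,\qquad\gamma:=2^{-\kappa}.
\]
We take $a$ large enough that $R\ge\max\{16,2^\kappa,4\kappa,4D^2\}$. Define $r_0:=1$ and
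\begin{equation}\label{eq:rd}
b_d:=r_dR^{\kappa+3},\qquad r_{d+1}:=r_d^2R^{\kappa+4}.
\end{equation}
Thus $r_d=R^{(\kappa+4)(2^d-1)}$, and $r_D\le R^{c_G}$.

\subsection{The noise}

Let $\beta:=(r_DR^{2\kappa+6})^{-t}$. For each $d\in\{0,\dots,D-1\}$, independently sample a $(2t\kappa\log R,\beta)$-biased string of $n\log R$ bits. View it as $n$ words of $\log R$ bits, and let $T^{(d)}$ be the set of $i$ whose word is zero. Let
\[
T:=T^{(0)}\cup\dots\cup T^{(D-1)}.
\]
The seed length follows from Fact~\ref{fact:bias}. By \eqref{eq:L1} we have $\Pr[i\in T]\le D(1/R+\beta)\le R^{-1/2}$, which is the first property.

Now fix $f$ and $A$. Each factor of $f$ has the form $g^{x_i}g'$. Moving the constants $g'$ to the right conjugates the elements $g$, so after renaming positions $f$ is a program times a constant. Renaming does not affect the bias of the strings above, and the constant can be absorbed into $A$. So we assume $f(x)=\prod_ig_i^{x_i}$.

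\subsection{The tree}

For an interval $I\subseteq[n]$, let $H_I:=\langle g_i:i\in I\rangle$ and $f_I(x):=\prod_{i\in I}g_i^{x_i}$. The nodes of the tree are intervals. The root is $[n]$ and has depth $0$. A node $I$ is a leaf if $H_I$ is trivial.

Otherwise, scan $I$ from left to right while maintaining a subgroup $K$, which is trivial at the start. If $g_i\in K$, move on. If $g_i\notin K$, call $i$ a \emph{pivot} of $I$ and replace $K$ by $\langle K,g_i\rangle$. If this makes $K=H_I$, declare that an \emph{epoch} ends at $i$, and reset $K$ to the trivial group. The children of $I$ are its maximal nonempty subintervals without pivots.

The elements of a child all lie in the current $K$, which is a proper subgroup of $H_I$. So the order of the group at least halves from parent to child, and all non-leaves have depth less than $D$. Each pivot at least doubles $|K|$. So each epoch has at most $D$ pivots, and so does the part of $I$ after the last epoch.

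Group the epochs of $I$ from the left into \emph{segments} of $|G|$ epochs each, and call what is left of $I$ the \emph{remainder}. Every segment, and the remainder, has at most $\kappa$ pivots. Every child lies inside one segment or inside the remainder.

\begin{claim}\label{claim:cover}
Let $\sigma$ be a segment of $I$. In the product $f_\sigma$, replace $f_J$ by an arbitrary element of $H_J$ for each child $J\subseteq\sigma$. As the bits at the pivots of $\sigma$ vary, the resulting product takes every value in $H_I$.
\end{claim}

\begin{proof}
Consider one epoch. Let $u_1,\dots,u_r$ be the group elements at its pivots, and let $K_s:=\langle u_1,\dots,u_s\rangle$, so that $K_r=H_I$. All elements before the first pivot are the identity. So for some fixed $v_s\in K_s$ the epoch contributes
\[
u_1^{x_1}v_1u_2^{x_2}\cdots v_{r-1}u_r^{x_r}=h_1^{x_1}\cdots h_r^{x_r}\,v,
\]
where $h_s:=(v_1\cdots v_{s-1})u_s(v_1\cdots v_{s-1})^{-1}$ and $v:=v_1\cdots v_{r-1}$. Since $v_1\cdots v_{s-1}\in K_{s-1}$, induction on $s$ gives $\langle h_1,\dots,h_s\rangle=K_s$. Hence the $h_s$ generate $H_I$.

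Let $Q\subseteq H_I$ be the set of values attainable by the part of $\sigma$ before this epoch. The set attainable after the epoch contains $(Q\cup Qh_1\cup\dots\cup Qh_r)v$. This is larger than $Q$ unless $Qh_s=Q$ for all $s$, and in that case $Q=H_I$. We start from $Q=\{1\}$, so $|G|$ epochs suffice.
\end{proof}

Let $v$ be a tuple of values for the children inside $\sigma$, and let the pivot bits of $\sigma$ be uniform. By the claim, the product over $\sigma$ equals each element of $H_I$ with probability at least $2^{-\kappa}=\gamma$. So its distribution can be written as
\begin{equation}\label{eq:split}
\gamma\cdot\mathrm{Uniform}(H_I)+(1-\gamma)\cdot\nu_{\sigma,v}
\end{equation}
for some distribution $\nu_{\sigma,v}$ on $H_I$.

\subsection{The random circuit}

Give each segment an independent coin that equals $1$ with probability $\gamma$. A segment of a node at depth $d$ is \emph{live} if all its pivots are in $T^{(d)}$. It is \emph{lucky} if it is live and its coin is $1$. A node is \emph{erased} if it has a lucky segment.

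We also draw the following, all independently: a uniform $u\in\zo^n$; a uniform $e_I\in H_I$ for each node $I$; and, for each segment $\sigma$ of $I$, a uniform $e_\sigma\in H_I$ and a sample $e_{\sigma,v}$ from $\nu_{\sigma,v}$ for every $v$. None of these choices depends on $z$.

Given $z$, define a value $F_I(z)\in H_I$ for each node, from the leaves up. A leaf has value $1$. For any other node, the value is the ordered product of the contributions of its segments and its remainder:
\begin{itemize}
\item A lucky segment $\sigma$ contributes $e_\sigma$.
\item A segment $\sigma$ that is live but not lucky contributes $e_{\sigma,v}$, where $v$ lists the values of the children inside $\sigma$.
\item Any other segment, and the remainder, contributes the ordered product of the values of the children inside it and the elements $g_i^{x_i}$ at its pivots, where $x:=z\star_Tu$.
\end{itemize}
Define $C_I(z)$ by the same recursion, except that an erased node $I$ has value $e_I$. Let $C(z)$ be the indicator of $C_{[n]}(z)\in A$.

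\begin{claim}\label{claim:law}
Fix $z$ and the sets $T^{(d)}$. For every node $I$, the random variables $f_I(z\star_TU)$, $F_I(z)$, and $C_I(z)$ have the same distribution.
\end{claim}

\begin{proof}
In each of the three processes, disjoint intervals use disjoint randomness. In particular the values of the children of a node are independent. We argue by induction from the leaves.

To compare the first two, condition on the values of the children of $I$. In both processes the contributions of the segments and the remainder are then independent. For a live segment they have the same distribution by \eqref{eq:split}, because all of its pivots lie in $T$. For the other parts they are defined in the same way.

To compare the last two, run the induction with all the coins fixed as well. If $I$ is not erased, the same rule is applied to independent children with the same distributions. If $I$ is erased, $F_I(z)$ is a product of elements of $H_I$, one of which is uniform and independent of the others. So it is uniform in $H_I$, as is $C_I(z)=e_I$.
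\end{proof}

This proves the identity in the second property of Lemma~\ref{lem:noise}. It remains to bound the size of $C$.

Call a node \emph{reached} if none of its proper ancestors is erased. Call it \emph{open} if it is reached and is neither erased nor a leaf. Let $P$ be the total number of pivots of open nodes. Once all the random choices are fixed, leaves and erased nodes have constant values. In an open node, each contribution is a function of at most $\kappa$ bits of $z$ and at most $\kappa+1$ values of children. The number of contributions is at most twice the number of pivots of the node. Encoding group elements in binary, we get
\begin{equation}\label{eq:size}
C\text{ has a circuit of size at most }c_G(P+1).
\end{equation}

\subsection{Few pivots survive}

For each node at depth $d$, group its segments from the left into \emph{chunks} of $b_d$ segments, leaving fewer than $b_d$ segments over. A chunk \emph{fails} if none of its segments is lucky. All chunks of an open node fail.

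\begin{claim}\label{claim:chunks}
Any $t$ fixed distinct chunks at depth $d$ all fail with probability at most $2(r_dR^2)^{-t}$, over $T^{(d)}$ and the coins at depth $d$.
\end{claim}

\begin{proof}
For a segment $\sigma$ with $s$ pivots, let $Y_\sigma$ be the indicator that it is lucky, and let $q_\sigma:=\gamma R^{-s}\ge R^{-\kappa-1}$. For the $j$-th chunk put
\[
W_j:=1-\frac1{b_d}\sum_{\sigma\text{ in chunk }j}\frac{Y_\sigma}{q_\sigma}.
\]
If the chunk fails then $W_j=1$. So the probability in question is at most $\E\prod_{j\le t}W_j^2$.

Suppose first that the string defining $T^{(d)}$ is uniform. The segments at depth $d$ are disjoint, so the $Y_\sigma$ are independent, with means $q_\sigma$. Hence the $W_j$ are independent, and $\E W_j^2\le R^{\kappa+1}/b_d=(r_dR^2)^{-1}$. The expectation is then at most $(r_dR^2)^{-t}$.

Now fix the coins. Each $Y_\sigma$ is either zero or the indicator that at most $\kappa\log R$ given bits vanish. So $\prod_jW_j^2$ has degree at most $2t\kappa\log R$, and its $L_1$ norm is at most $(1+R^{\kappa+1})^{2t}\le R^{(2\kappa+4)t}$. By \eqref{eq:L1}, passing to the small-bias string changes the expectation by at most $\beta R^{(2\kappa+4)t}\le(r_dR^2)^{-t}$.
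\end{proof}

\begin{claim}\label{claim:level}
Fix $T^{(0)},\dots,T^{(d-1)}$ and the coins at depths less than $d$, where $d<D$. This determines the reached nodes at depth $d$. Suppose there are at most $tr_d$ of them. Then, except with probability $R^{-t}$, the open nodes at depth $d$ have in total at most $tr_{d+1}$ pivots and at most $tr_{d+1}$ children.
\end{claim}

\begin{proof}
Suppose the open nodes at depth $d$ have at least $t$ chunks in total. Then there are integers $k_I\ge0$, indexed by the reached nodes $I$ at depth $d$ and summing to $t$, such that the first $k_I$ chunks of each $I$ exist and fail. The number of such vectors $(k_I)$ is at most
\[
\binom{tr_d+t-1}{t}\le(2er_d)^t .
\]
The randomness at depth $d$ is independent of what we fixed. By Claim~\ref{claim:chunks} and a union bound, this event has probability at most $2(2e/R^2)^t\le R^{-t}$.

Assume it does not occur. A node with $k$ chunks has at most $\kappa b_d(k+1)$ pivots. So the open nodes at depth $d$ have at most $\kappa b_d(t+tr_d)\le2\kappa b_dr_dt$ pivots. An open node has at least one pivot, and hence at most twice as many children as pivots. Finally, $4\kappa b_dr_dt\le tr_{d+1}$ by \eqref{eq:rd} and $R\ge4\kappa$.
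\end{proof}

There is one reached node at depth $0$, and the reached nodes at depth $d+1$ are the children of the open nodes at depth $d$. Apply Claim~\ref{claim:level} for $d=0,\dots,D-1$. Except with probability $DR^{-t}$ we get $P\le Dtr_D$. By \eqref{eq:size}, the circuit then has size at most $tR^a$, if $a\ge D$ is large enough in terms of $G$. This completes the proof of Lemma~\ref{lem:noise}.\qed

\section{Fooling small circuits with advice: Proof of Lemma~\ref{lem:advice}}\label{sec:advice}

The circuits may read any of the $n$ variables, so there are too many of them for a union bound. We first hash the variables into $B$ buckets. A few of the variables that are read may collide, and we repair this with a small-bias string.

\paragraph{The generator.}
Let $\delta:=R^{-t}$. The short seed $y$ consists of three independent parts:
\begin{itemize}
\item a seed for a function $h\colon[n]\to\zo^{\log B}$ whose table is $(2t\log B,B^{-t})$-biased, where we identify $\zo^{\log B}$ with $[B]$;
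\item a seed for a $(2t,(2R)^{-t})$-biased string $V\in\zo^n$;
\item a seed $y'$ for the $(2B,\delta)$-extractor of Fact~\ref{fact:ext}, with input length
\[
|S|:=2B+2M\log(8B)+t\log R+1 .
\]
\end{itemize}
Let $s:=\Ext(S,y')\in\zo^B$. The output is the string $z$ with
\[
z_i:=s_{h(i)}\oplus V_i .
\]
Since $B\ge RM$ and $M\ge t$, the lengths of $S$ and $y$ are as claimed.

\paragraph{Replacing $s$ by a uniform string.}
Let $\mathcal T$ be the set of functions on $\zo^B$ computed by circuits with at most $M$ gates. Then $|\mathcal T|\le(16(B+M)^2)^M\le(8B)^{2M}$. Fix $\tau\in\mathcal T$. Fewer than $2^{2B}$ strings $S$ satisfy
\[
\E_{y'}\tau(\Ext(S,y'))>\E\tau(U)+\delta ,
\]
since otherwise the uniform distribution on these strings would contradict the extractor property. The same holds for deviations below the mean. By a union bound, all but a fraction $2^{2B+1-|S|}|\mathcal T|\le\delta$ of the strings $S$ have deviation at most $\delta$ for every $\tau\in\mathcal T$.

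Fix such an $S$. We show that it is good. Let $C$ be a circuit of size at most $M$. For each fixed $h$ and $V$, the map $s\mapsto C(z)$ belongs to $\mathcal T$: replace each variable that $C$ reads by a gate computing $s_{h(i)}$ or its negation. So making $s$ uniform changes $\E C(z)$ by at most $\delta$.

\paragraph{The case of uniform $s$.}
Let $J$ be the set of variables read by $C$, so $|J|\le M$. Say that $i\in J$ \emph{collides} if $h(i)=h(i')$ for some $i'\in J$ with $i'<i$.

Choose $t$ distinct elements $i\in J$, and for each of them an $i'\in J$ with $i'<i$. For a uniform $h$, the $t$ equations $h(i)=h(i')$ hold with probability $B^{-t}$, as one sees by revealing $h$ in increasing order. They define a linear subspace and involve at most $2t\log B$ bits. So by \eqref{eq:L1} they hold for our $h$ with probability at most $2B^{-t}$. Hence the probability that at least $t$ elements collide is at most
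\[
\binom Mt M^t\cdot2B^{-t}\le2\Bigl(\frac{eM^2}{tB}\Bigr)^t\le\delta .
\]

Fix an $h$ for which the set $J'$ of colliding elements has size less than $t$. For $i\in J'$, let $i^*\in J\setminus J'$ be the least element of $J$ in the same bucket. The elements of $J\setminus J'$ lie in distinct buckets, so $z_{J\setminus J'}$ is uniform and independent of $V$. The bits
\[
z_i\oplus z_{i^*}=V_i\oplus V_{i^*}\qquad(i\in J')
\]
depend on fewer than $2t$ bits of $V$, and they would be jointly uniform if $V$ were uniform. So they are within distance $2^t(2R)^{-t}=\delta$ of uniform. Together with $z_{J\setminus J'}$ they form an invertible linear image of $z_J$. Thus $z_J$ is $\delta$-close to uniform.

The three errors add up to $3\delta$, which proves the lemma.\qed

\section{Proof of Theorem~\ref{thm:nil}}

Fix $w$ throughout this section. Say that a pair $(G,\Sigma)$ is \emph{easy} if there is an explicit PRG that $\eps$-fools $w$-block products over $G$ with alphabet $\Sigma$, with seed length $c_{G,\Sigma,w}\log(n/\eps)$, for all $n$ and $\eps$. We prove two closure properties.

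\begin{lemma}[Adding a $p$-group]\label{lem:add}
Let $P$ be a $p$-group and let $\Sigma=\F_p^r$. There is an integer $k$ such that for every finite group $K$, if $(K^k,\Sigma)$ is easy then $(P\times K,\Sigma)$ is easy.
\end{lemma}

\begin{lemma}[Changing the alphabet]\label{lem:change}
Let $G$ be any finite group, let $\Sigma=\F_q^r$ for a prime $q$, and let $\Sigma'$ be a finite set with $|\Sigma'|\ge4|G||\Sigma|^{w+1}$. If $(G,\Sigma')$ is easy then $(G,\Sigma)$ is easy.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
We show that $(G,\F_q^r)$ is easy for every nilpotent $G$, every prime $q$, and every $r$. The theorem is the case $\F_2$. We use induction on the number of primes dividing $|G|$. The trivial group needs no seed.

Otherwise write $G=P\times K$, where $P$ is a nontrivial $p$-group and $K$ is nilpotent of order prime to $p$. Every power of $K$ is nilpotent and involves fewer primes than $G$. By induction and Lemma~\ref{lem:add}, $(G,\F_p^{r'})$ is easy for every $r'$. Choose $r'$ large enough and apply Lemma~\ref{lem:change}.
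\end{proof}

\subsection{Adding a $p$-group: Proof of Lemma~\ref{lem:add}}

The next claim is the inductive step in Viola's generator for polynomials \cite{Vio09}. We include the proof because we need it for functions that do not come from polynomials.

\begin{claim}\label{claim:deriv}
Let $F$ be a complex function on a finite commutative group with $|F|=1$ everywhere, and let $0<\eta\le1$. Suppose the distribution $W$ satisfies, for all $u$ and $v$,
\[
\Bigl|\E\bigl[F(W+u)\overline{F(W+v)}\bigr]-\E\bigl[F(U+u)\overline{F(U+v)}\bigr]\Bigr|\le\eta .
\]
Let $Y$ be $\eta$-biased and independent of $W$. Then $|\E F(W+Y)-\E F(U)|\le3\sqrt\eta$.
\end{claim}

\begin{proof}
Let $\mu:=\E F(U)$ and $\mu':=\E F(W+Y)$. Average the hypothesis over $u$ drawn from $Y$ and a uniform $v$. This gives $|\mu|\,|\mu'-\mu|\le\eta$, so we are done if $|\mu|\ge\sqrt\eta$.

Otherwise, apply Cauchy--Schwarz, then the hypothesis with $u$ and $v$ drawn independently from $Y$, and then Parseval's identity:
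\[
|\mu'|^2\le\E_W\Bigl|\E_YF(W+Y)\Bigr|^2\le\E_U\Bigl|\E_YF(U+Y)\Bigr|^2+\eta\le|\mu|^2+\eta^2+\eta\le3\eta .
\]
Hence $|\mu'-\mu|\le(1+\sqrt3)\sqrt\eta$.
\end{proof}

Let $\omega:=e^{2\pi i/p}$. Let $\mathcal F(j,K)$ be the class of functions on $\Sigma^n=\F_p^{rn}$ of the form
\[
F(x)=\omega^{Q(x)}\,\tau(h(x)),
\]
where $Q$ is a polynomial of degree at most $j$, $h$ is a $w$-block product over $K$, and $\tau\colon K\to\{-1,1\}$.

\begin{claim}\label{claim:class}
Fix $j\ge0$. If $(K^{2^j},\Sigma)$ is easy, there is an explicit $X$ with seed length $O(\log(n/\eps))$ such that $|\E F(X)-\E F(U)|\le\eps$ for all $F\in\mathcal F(j,K)$. The constant depends on $j$, $K$, $\Sigma$, and $w$.
\end{claim}

\begin{proof}
We use induction on $j$, for all $K$ at once. For $j=0$ the polynomial is constant, and the claim is immediate. Let $j\ge1$ and $F\in\mathcal F(j,K)$. For fixed $u$ and $v$, the polynomial $Q(x+u)-Q(x+v)$ has degree at most $j-1$. The map $x\mapsto(h(x+u),h(x+v))$ is a $w$-block product over $K^2$. So
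\[
x\mapsto F(x+u)\overline{F(x+v)}\quad\text{belongs to}\quad\mathcal F(j-1,K^2).
\]
Since $(K^2)^{2^{j-1}}=K^{2^j}$, induction gives a distribution $W$ for this class with error $\eta:=(\eps/3)^2$. Add an $\eta$-biased $Y$ from Fact~\ref{fact:bias} and apply Claim~\ref{claim:deriv}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:add}]
Let $m:=|P|$. The regular representation embeds $P$ in $\mathrm{GL}_m(\F_p)$. By Sylow's theorem, a conjugate of the image consists of upper unitriangular matrices, and we identify $P$ with this conjugate.

Write a $w$-block product over $P\times K$ as $f=(f',h)$. Then $f'(x)=\prod_j(\mathrm{Id}+N_j(x_{I_j}))$, where each $N_j$ is strictly upper triangular. The entries of $N_j$ are functions of at most $wr$ field elements, hence polynomials of degree at most $wr(p-1)$. Any product of $m$ strictly upper triangular matrices is zero. So the entries of $f'$ are polynomials of degree at most $d:=mwr(p-1)$.

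Fix $g=(g',g'')\in P\times K$, and let $\tau$ be $1$ at $g''$ and $-1$ elsewhere. For a uniform matrix $\Lambda\in\F_p^{m\times m}$ we have
\[
\mathbf 1[f(x)=g]=\E_\Lambda\Bigl[\omega^{\langle\Lambda,f'(x)-g'\rangle}\Bigr]\cdot\frac{1+\tau(h(x))}2 .
\]
This is a convex combination of functions in $\mathcal F(d,K)$. Take $k:=2^d$ and apply Claim~\ref{claim:class} with error $\eps/(|P||K|)$.
\end{proof}

\subsection{Changing the alphabet: Proof of Lemma~\ref{lem:change}}

We need a Fourier bound for block products. For bits such bounds appear in \cite{RSV13,LPV22}. We give their argument for our alphabets, using the potential function of \cite{BRRY14}.

Let $f=f_1(x_{I_1})\cdots f_\ell(x_{I_\ell})$, let $g\in G$, and let $\phi:=\mathbf 1[f=g]$. A character with a nonzero coefficient in $\phi$ has the form $\chi=\chi_1\cdots\chi_\ell$, where $\chi_j$ is a character of $\Sigma^{I_j}$. Let $L_{1,k}(\phi)$ be the sum of $|\widehat\phi(\chi)|$ over those $\chi$ with exactly $k$ nontrivial $\chi_j$.

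\begin{claim}\label{claim:growth}
$L_{1,k}(\phi)\le(2|G||\Sigma|^w)^k$ for all $k\ge0$.
\end{claim}

\begin{proof}
For $0\le j\le\ell$ and $v\in G$, let $\rho_j(v)$ be the probability that $vf_{j+1}\cdots f_\ell=g$ on a uniform input. With $\alpha$ and $\alpha'$ uniform and independent in $\Sigma^{I_j}$, put
\[
\Phi_j:=\sum_{u,v\in G}|\rho_j(u)-\rho_j(v)|,\qquad
\lambda_j:=\sum_{v\in G}\E_{\alpha,\alpha'}\bigl|\rho_j(vf_j(\alpha))-\rho_j(vf_j(\alpha'))\bigr| .
\]
We have $\rho_{j-1}(v)=\E_\alpha\rho_j(vf_j(\alpha))$, and right multiplication permutes $G$. Therefore
\[
\Phi_{j-1}\le\sum_{u\ne v}\E_{\alpha,\alpha'}\bigl|\rho_j(uf_j(\alpha))-\rho_j(vf_j(\alpha'))\bigr|=\Phi_j-\lambda_j .
\]
It follows that $\sum_j\lambda_j\le\Phi_\ell\le2|G|$.

We now use induction on $k$, for all block products and all $g$ at once. The case $k=0$ is clear. Let $k\ge1$, and let $\chi_j$ be the last nontrivial component of $\chi$. With $\phi_{j,v}:=\mathbf 1[f_1\cdots f_{j-1}=v]$ we have
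\[
\widehat\phi(\chi)=\sum_{v\in G}\widehat{\phi_{j,v}}(\chi_1\cdots\chi_{j-1})\cdot\E_\alpha\Bigl[\rho_j(vf_j(\alpha))\overline{\chi_j(\alpha)}\Bigr].
\]
Since $\chi_j$ has mean zero, the last expectation does not change if we subtract $\rho_j(vf_j(\alpha'))$ from $\rho_j(vf_j(\alpha))$. So its absolute value is at most the $v$-th term of $\lambda_j$. There are at most $|\Sigma|^w$ choices of $\chi_j$. Summing over $\chi$ and using the induction hypothesis for $\phi_{j,v}$,
\[
L_{1,k}(\phi)\le(2|G||\Sigma|^w)^{k-1}\cdot|\Sigma|^w\sum_j\lambda_j\le(2|G||\Sigma|^w)^k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:change}]
Choose a map $\psi\colon\Sigma'\to\Sigma$ all of whose fibers have size within $1$ of $|\Sigma'|/|\Sigma|$. Every nontrivial character $\chi$ of $\Sigma$ then satisfies
\[
|\E\chi(\psi(U))|\le\frac{|\Sigma|}{|\Sigma'|}\le\theta:=\frac1{4|G||\Sigma|^w}.
\]
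Let $Y$ be the output of the generator for $(G,\Sigma')$ with error $\eps/2$. Let $X$ be an independent $\beta$-biased distribution on $\Sigma^n$, where $\beta:=\eps/|G|$. We output $X+\psi(Y)$, with $\psi$ applied to each coordinate. The seed length is $O(\log(n/\eps))$.

For each fixed $X$, the map $y\mapsto f(X+\psi(y))$ is a $w$-block product with alphabet $\Sigma'$. So we may replace $Y$ by $U$ at a cost of $\eps/2$. A character that is nontrivial on $k\ge1$ blocks is nontrivial on at least $k$ coordinates, so its expectation under $X+\psi(U)$ is at most $\beta\theta^k$ in absolute value. By Claim~\ref{claim:growth}, for each $g\in G$,
\[
\bigl|\Pr[f(X+\psi(U))=g]-\Pr[f(U)=g]\bigr|\le\beta\sum_{k\ge1}\theta^k(2|G||\Sigma|^w)^k=\beta .
\]
This contributes at most $|G|\beta/2=\eps/2$ to the statistical distance.
\end{proof}

\end{document}
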